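\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\Lip}{\operatorname{Lip}}

\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\title[A hyperbolic group without special representations]{An a-T-menable hyperbolic group without special representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
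We construct an a-T-menable Gromov hyperbolic group whose equivariant Hilbert compression exponent is strictly smaller than $1/2$.
It has no geometric action on a geodesic space with a roughly conditionally negative distance, which answers a question of Boucher \cite{Bou}.
For every choice of strongly hyperbolic distance, its special representation does not exist and its Knapp--Stein operators fail to be positive near the trivial representation.
The group is a graph of complex hyperbolic lattices glued along surface groups.
Its cocycles are controlled by a balance law for the energy of pluriharmonic maps, and its a-T-menability comes from an action by similarities on a Hilbert space.
\end{abstract}

\maketitle

{\small \textbf{Key words:} Haagerup property, hyperbolic groups, Hilbert compression, complementary series, pluriharmonic maps, Deligne--Mostow lattices.}

\section{Introduction}

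A countable group is \emph{a-T-menable} if it acts properly by affine isometries on a Hilbert space \cite{CCJJV}.
The classical hyperbolic examples act convex cocompactly on real or complex hyperbolic spaces, or geometrically on CAT(0) cube complexes.
The natural distances on these spaces are conditionally negative \cite{FH} \cite{NR}, so in each case there is a cocycle $b$ with $\|b(g)\|^2$ comparable to the word length $|g|$.
No non-amenable group admits a larger exponent \cite{GK} \cite{CTV} \cite{NP}.
The same growth was recently obtained for uniformly bounded representations of $Sp(n,1)$ in \cite{BG}.

Boucher showed in \cite{Bou} that cocycles of this kind are what is needed to carry the complementary series of \cite{Bou2}, and the special representation at their end, from rank one Lie groups to hyperbolic groups.
He asked whether every a-T-menable hyperbolic group has such a geometry.
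We show that the answer is no, and that the failure is by a power of the word length.

\subsection{Statement of the results}
The \emph{equivariant Hilbert compression exponent} $\comp(\Ga)$ of a finitely generated group is the supremum of the $a\ge0$ for which some cocycle $b$ of an orthogonal representation satisfies $|g|^a\prec 1+\|b(g)\|$ on $\Ga$.

\begin{thm}\label{thm:main}
There exists a torsion-free, one-ended Gromov hyperbolic group $\Ga$ which is a-T-menable and satisfies $\comp(\Ga)<\frac12$.
\end{thm}

Outside the hyperbolic world even amenable groups can have small exponent \cite{Aus}.
As far as we know, no a-T-menable hyperbolic group was known to lack a cocycle with $\|b(g)\|^2\asymp|g|$.

The slow growth of the cocycles is already visible on a subgroup which, on its own, has exponent $\frac12$:

\begin{thm}\label{thm:walk}
The group $\Ga$ contains a quasi-convex copy $A$ of a uniform lattice of $U(n,1)$, for some $n$, with the following property.
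Let $(Z_k)_k$ be a simple random walk on $A$.
There is $\kappa\in(0,1)$ such that every cocycle $b$ of every orthogonal representation of $\Ga$ satisfies
$$\E\|b(Z_k)\|^2\prec k^{1-\kappa}\qquad(k\ge1).$$
\end{thm}

Following \cite{Bou}, an invariant distance $d$ on $\Ga$ is \emph{roughly conditionally negative} if it stays within a bounded error of $\|b(g)-b(h)\|^2$ for some cocycle $b$.
Suppose that $d$ is roughly geodesic, strongly hyperbolic and quasi-isometric to a word distance.
Let $\delta$ be its critical exponent, $\nu$ its Patterson--Sullivan measure and $(\xi,\eta)$ its Gromov product.
Write $I'$ and $I_s$, $s>\frac12$, for the operators on $L^2(\partial\Ga,\nu)$ with kernels $(\xi,\eta)$ and $e^{2(1-s)\delta(\xi,\eta)}$.
The special representation is defined when $I'$ is positive on the space $L_0^2$ of functions with zero average, and the complementary series at $s$ when $I_s$ is positive.

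\begin{thm*}[{\cite[Theorem 2]{Bou}}]
Such a distance is roughly conditionally negative if and only if $I'$ is positive on $L^2_0$, if and only if $I_s$ is positive for all $s\in(\frac12,1]$.
\end{thm*}

Item (1) below answers the question raised after this theorem in \cite{Bou}.

\begin{thm}\label{thm:cons}
The a-T-menable hyperbolic group $\Ga$ has the following properties.
\begin{enumerate}
\item It has no geometric action on a proper roughly geodesic space whose distance is roughly conditionally negative along an orbit.
\item For every distance $d$ as above, $I'$ is not positive on $L^2_0$, and there is $s_0<1$ such that $I_s$ is positive for no $s\in(s_0,1)$.
\item It has no isometric action with quasi-isometrically embedded orbits on an $L^1$-space, on a median space, or on a real or complex hyperbolic space of finite or infinite dimension.
\end{enumerate}
\end{thm}

Let us describe the mechanism, pretending that equivariant harmonic maps into Hilbert spaces always exist.
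On a compact ball quotient they are pluriharmonic, by the argument of Siu and Sampson \cite{Siu} \cite{Sam}, so they stay harmonic on complex curves.
Their energy on a curve is therefore an invariant of the restricted affine action, and it depends linearly on the homology class of the curve.

We find a lattice $A$ containing the same Riemann surface twice: as a complex geodesic, and as a bent surface of strictly smaller energy.
We then attach Deligne--Mostow lattices to $A$ in such a way that a homology relation forces the two copies to carry the same energy.
After averaging over the commensurator, this energy has to vanish.

The balance law does not constrain actions by \emph{similarities}, because the scale may change along each edge of the graph of groups.
The forgetful maps of the Deligne--Mostow lattice provide enough cocycles to build such an action.
Its isometric part is a normal subgroup with abelian quotient, and this gives a-T-menability.

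\begin{rem}
We do not compute $\kappa$, and we do not know whether $\comp(\Ga)$ is positive.
\end{rem}

\subsection{Organisation}
Section \ref{sec:prelim} collects facts on ball quotients and equivariant maps.
The group is built in Section \ref{sec:group}.
Theorem \ref{thm:walk} is proved in Section \ref{sec:growth}.
Section \ref{sec:haag} establishes a-T-menability and ends with the proofs of Theorems \ref{thm:main} and \ref{thm:cons}.
It relies on a general gluing result, proved in Appendix \ref{app}.

\subsection{Notations and conventions}
The notation $a\prec b$ means $a\le Cb$ for a constant $C$, and $a\asymp b$ means $a\prec b\prec a$.
Hilbert spaces are regarded as real, and affine actions are isometric unless stated otherwise.
The \emph{displacement function} of a point $x$ is $g\mapsto\|gx-x\|^2$.
Displacement functions are exactly the conditionally negative functions, and each of them determines the action on the closed affine hull of the orbit \cite[Appendix C]{BHV}.

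\section{Preliminaries}\label{sec:prelim}

\subsection{The ball and its affine action}
Let $\B^m\subset\C^m$ be the unit ball with the distance given by
$$\cosh^2 d(x,y)=\frac{|1-\la x,y\ra|^2}{(1-|x|^2)(1-|y|^2)}.$$
The disc $\B^1$ and all complex geodesics have curvature $-4$.
The real form $\HH^m=\B^m\cap\R^m$ has curvature $-1$.
The map
$$\Phi(x)=\bigoplus_{k\ge1}\frac{x^{\otimes k}}{\sqrt k}$$
satisfies $\|\Phi(x)-\Phi(y)\|^2=2\log\cosh d(x,y)$.
Hence the isometry group of $\B^m$ has a proper affine action on the closed real span $\cH_m$ of $\Phi(\B^m)$, for which $\Phi$ is equivariant.
For a complex geodesic $M$,
\begin{equation}\label{eq:hull}
d\big(\Phi(x),\overline{\operatorname{aff}}\,\Phi(M)\big)^2=2\log\cosh d(x,M).
\end{equation}
Indeed we may assume that $0$ is the point of $M$ closest to $x$, and then $\Phi(x)\perp\Phi(M)$.

\subsection{Equivariant maps and energy}
Let $Y=\Lambda\backslash\B^m$ be a closed complex hyperbolic manifold with K\"ahler form $\omega$.
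For a Lipschitz map $f$ from $\B^m$ to a Hilbert space or a Riemannian manifold, equivariant for an isometric action of $\Lambda$, define
$$e(f)=\text{the mean of }\|df(v)\|^2\text{ over the unit tangent bundle of }Y.$$
This number does not change when $\Lambda$ is replaced by a subgroup of finite index.

Let $\Lambda$ act affinely on a Hilbert space.
The difference of two equivariant maps is a section of the associated flat bundle over $Y$.
We take $L^2$-norms for the normalised volume.
We write $\square$ for the non-negative Hodge Laplacian of the bundle, scaled so that
\begin{equation}\label{eq:expand}
e(f+w)=e(f)+2(\square f,w)+e(w)
\end{equation}
for smooth equivariant maps $f$ and Lipschitz sections $w$.
Harmonic maps need not exist, and we use the following substitute.

\begin{lem}\label{lem:resolvent}
Let $f^0$ be a smooth equivariant map with $\|df^0\|_{C^3}\le1$, and let $0<\lambda\le1$.
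Put $w=-(\square+\lambda)^{-1}\square f^0$ and $f=f^0+w$, and let $r\ge\max\{1,\|w\|_2\}$.
With constants depending only on $Y$,
$$\|w\|_{C^2}\prec r,\qquad \|df\|_{C^1}^2\prec e(f)+\lambda^2r^2,\qquad \|dd^cf\|_\infty\prec\lambda r.$$
In particular there is a constant $C_Y$ such that, on the unit tangent bundle of $\B^m$,
\begin{equation}\label{eq:lip}
\Lip\big(v\mapsto\|df(v)\|^2\big)\le C_Y\,(e(f)+\lambda^2r^2).
\end{equation}
\end{lem}

\begin{proof}
Interior elliptic estimates hold for Hilbert-valued forms with the same constants as for scalar forms, as one sees by pairing with unit vectors.
The first bound thus follows from $(\square+\lambda)w=-\square f^0$.
Since $\square f=-\lambda w$ and $Y$ is K\"ahler,
$$\square\, df=-\lambda\, dw,\qquad \square\, dd^cf=-\lambda\, dd^cw.$$
The first equation gives the second bound, and the second gives $\|dd^cf\|_\infty\prec\|dd^cf\|_2+\lambda r$.

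It remains to see that $\|dd^cf\|_2\asymp\|\square f\|_2=\lambda\|w\|_2$.
This is clear for $m=1$.
For $m\ge2$ the form $\la dd^cf\wedge dd^cf\ra\wedge\omega^{m-2}$ is exact on $Y$.
It equals a non-zero constant times $(|\operatorname{tr}_\omega dd^cf|^2-|dd^cf|^2)\,\omega^m$, and $\operatorname{tr}_\omega dd^cf$ is a constant multiple of $\square f$.
We conclude by integrating.
\end{proof}

\subsection{A Deligne--Mostow lattice}\label{sub:DM}
Let $Z=\overline{M}_{0,5}$ be the del Pezzo surface of degree five.
It contains ten lines $L_{ij}$, along which the marked points $i$ and $j$ collide.
They satisfy $L_{ij}^2=-1$ and $\sum L_{ij}=-2K_Z$, and two distinct lines meet exactly when their labels are disjoint.

Forgetting the $i$-th point gives a map $Z\to\overline M_{0,4}=\mathbb P^1$.
The four lines whose label contains $i$ are sections of it.
Its fibres over the three boundary points are the three reduced divisors $L_{jk}+L_{lm}$ with $\{i,j,k,l,m\}=\{1,\dots,5\}$.

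\begin{thm*}[\cite{DM}, weights $(\frac25,\frac25,\frac25,\frac25,\frac25)$; see also \cite{YY}]
The orbifold $Z$, with weight $5$ on each of the ten lines, is the quotient of $\B^2$ by a uniform lattice $G<PU(2,1)$.
This lattice is commensurable with the integral points of a hermitian form over $\Q(\zeta_5)$ which has signature $(2,1)$ and a definite Galois conjugate.
\end{thm*}

The components of the preimage of $L_{ij}$ in $\B^2$ are complex geodesics.
We call them the \emph{mirrors with label $ij$}.
Let $\Delta$ be the orientation-preserving $(5,5,5)$ triangle group acting on $\B^1$.
We identify the targets of the five forgetful maps with $\Delta\backslash\B^1$, in such a way that the first two maps agree on $L_{12}$.

Since each singular fibre consists of lines of weight $5$, the forgetful maps are orbifold maps.
They lift to holomorphic maps $P_i:\B^2\to\B^1$, equivariant for homomorphisms $p_i:G\to\Delta$.
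These maps are studied in \cite{Der}.
A mirror $M$ is the universal orbifold cover of its line, so:
\begin{itemize}
\item if $i$ belongs to the label of $M$, then $P_i:M\to\B^1$ is an isometry;
\item otherwise $P_i$ is constant on $M$;
\item if $M$ has label $12$, then $P_1=\delta_M P_2$ on $M$ for some $\delta_M\in\Delta$.
\end{itemize}

Let $G_0<G$ be torsion-free of finite index, and let $C_{ij}$ be the reduced preimage of $L_{ij}$ in $Z_0=G_0\backslash\B^2$.
Given a smooth $G_0$-equivariant map $f$ from $\B^2$ to a Hilbert space, let $e_{ij}(f)$ be the mean of $\|df(v)\|^2$ over the unit tangent bundle of $C_{ij}$.

\begin{lem}\label{lem:balance}
Up to errors $O(\|df\|_\infty\|dd^cf\|_\infty)$, with constants depending only on $G_0$,
$$e_{ij}(f)+e_{kl}(f)=e_{ik}(f)+e_{jl}(f)\quad(i,j,k,l\text{ distinct}),\qquad e(f)=\frac1{10}\sum_{i<j}e_{ij}(f).$$
\end{lem}

\begin{proof}
The pull-back of $L_{ij}$ is $5C_{ij}$.
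Thus $C_{ij}+C_{kl}=C_{ik}+C_{jl}$ in real homology, and the ramification formula gives $K_{Z_0}=(4-\frac52)\sum C_{ij}$.
So the class of $\omega$ is proportional to $\sum C_{ij}$, and the ten curves have the same area.

The real $2$-form $\Omega_f=\la df\wedge d^cf\ra$ on $Z_0$, with $d^cf=-df\circ J$, satisfies
$$\Omega_f(v,Jv)=\|df(v)\|^2+\|df(Jv)\|^2,\qquad d\Omega_f=-\la df\wedge dd^cf\ra.$$
Hence
$$2e_{ij}(f)=\frac{\int_{C_{ij}}\Omega_f}{\int_{C_{ij}}\omega},\qquad 2e(f)=\frac{\int_{Z_0}\Omega_f\wedge\omega}{\int_{Z_0}\omega^2}.$$
In each claimed identity, the difference of the two sides is therefore the value on $\Omega_f$ of a fixed null-homologous combination of divisors and of $\omega$.
By the Poincar\'e--Lelong formula this current is the differential of an integrable form, so the value is $O(\|d\Omega_f\|_\infty)$.
\end{proof}

\section{Construction of the group}\label{sec:group}

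\subsection{A surface of small energy}
The aim of this subsection is the following statement.

\begin{prop}\label{prop:surface}
There exist an odd integer $n$, a torsion-free uniform lattice $A<U(n,1)$ with dense commensurator, and a torsion-free subgroup $\Delta_1<\Delta$ of finite index, with the following properties.
\begin{enumerate}
\item There is a homomorphism $\alpha:\Delta\to O(n,1)$ with $\alpha(\Delta_1)\subset A$, whose orbit map $h\mapsto\alpha(h)0$ is a quasi-isometric embedding with values in $\HH^{n-2}$.
\item There is a Lipschitz map $u:\B^1\to\B^n$, equivariant for $\alpha|_{\Delta_1}$, with $\rho:=e(u)<1$.
\item There is an isometry $\iota$ from $\B^1$ onto a complex geodesic of $\B^n$, equivariant for a homomorphism $\beta:\Delta_1\to A$. In particular $e(\iota)=1$.
\end{enumerate}
\end{prop}

The surface is obtained by bending right-angled pentagons into new orthogonal directions.
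This is in the spirit of Bourdon's realisation of hyperbolic buildings in real hyperbolic spaces \cite{Bd}.
For other convex cocompact subgroups of arithmetic lattices over $\Q(\sqrt5)$, see \cite{DLMR}.

Tile $\B^1$ by regular pentagons with angles $\pi/5$, called \emph{chambers}.
The reflections in the sides of a base chamber $c_*$ generate the Coxeter group
$$W=\la s_i,\ i\in\Z/5\mid s_i^2,\ (s_is_{i+1})^5\ra,$$
and every edge has a type $i\in\Z/5$.
The full symmetry group $\widehat W$ of the tiling is the $(2,5,10)$ reflection group.
A $(5,5,5)$ triangle is the union of two $(2,5,10)$ triangles, so we may assume $\Delta<\widehat W$.

The \emph{strip} $S_i(c)$ is the set of chambers that can be reached from $c$ by crossing only edges of types $i\pm1$.
Strips correspond to cosets of $\la s_{i-1},s_{i+1}\ra$, and they are convex: a minimal gallery which leaves a strip never returns to it.

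Let $N$ be a large integer.
Finitely generated subgroups of virtual surface groups are separable \cite{Sco}.
So there is a subgroup $W_N<W$ of finite index, normal in $\widehat W$, such that two distinct strips meeting a common gallery of length at most $N$ are never in the same $W_N$-orbit.

Let $\Pi\subset\HH^2\subset\R^{2,1}$ be the regular \emph{right-angled} pentagon in the hyperboloid model, with centre $o$ and inward unit normals $v_i$.
Then $\la v_i,v_{i+1}\ra=0$ and $\la v_i,v_{i+2}\ra=-\varphi$, where $\varphi=\frac{1+\sqrt5}2$.
Let $V$ be the orthogonal sum of $\R^{2,1}$ and a Euclidean space with an orthonormal basis $(e_S)$ indexed by the strips modulo $W_N$.
For a strip $S=S_i(c)$, let $R_S$ be the reflection exchanging $v_i$ and $e_S$:
$$R_Sx=x-\la x,v_i-e_S\ra(v_i-e_S).$$
If $c$ and $c'$ are adjacent along an edge of type $i$, put
$$T(c,c')=R_{S_i(c)}R_{S_i(c')}.$$

Consider the product of these operators around a vertex, where edges of types $i$ and $i+1$ alternate.
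The factors of type $i$ commute with those of type $i+1$.
Crossing an edge of one type does not change the strip of the other type.
So the factors of each type telescope, and the product is trivial.
Multiplying along galleries therefore defines $T(c,c')$ for all pairs of chambers, with $T(c,c')T(c',c'')=T(c,c'')$.

\begin{lem}\label{lem:qi}
If $N$ is large enough, $c\mapsto T(c_*,c)o$ is a quasi-isometric embedding of the set of chambers into the hyperbolic space of $V$.
\end{lem}

\begin{proof}
Let $c_0,\dots,c_k$ be a minimal gallery of type $i_1\cdots i_k$ with $k\le N$.
Let $Q_i$ be the orthogonal projection of $\R^{2,1}$ onto $v_i^\perp$.
We claim that
$$T(c_j,c_k)o=Q_{i_{j+1}}\cdots Q_{i_k}o+z_j,$$
where $z_j$ is a combination of vectors $e_S$ for strips $S$ which contain some $c_l$ with $l>j$ but do not contain $c_j$.

This is clear for $j=k$.
Assume it for $j$, and write $i=i_j$, $S=S_i(c_{j-1})$, $S'=S_i(c_j)$ and $y=Q_{i_{j+1}}\cdots Q_{i_k}o$.
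The strip $S'$ contains $c_j$, and by convexity $S$ contains no $c_l$ with $l\ge j$.
By the choice of $W_N$, the vectors $e_S$, $e_{S'}$ and $z_j$ are pairwise orthogonal.
Hence
$$R_SR_{S'}(y+z_j)=Q_iy+\la y,v_i\ra e_{S'}+z_j.$$
By convexity, none of the strips occurring on the right contains $c_{j-1}$.
This proves the claim.

Up to scaling, $Q_i$ is the nearest point projection of $\Pi$ onto its $i$-th side.
It multiplies $\sqrt{-\la y,y\ra}$ by the hyperbolic cosine of the distance travelled.
Among six consecutive letters of a reduced word of $W$, two correspond to disjoint sides of $\Pi$.
Such sides are at distance $\operatorname{arccosh}\varphi>1$, so one of these six projections travels at least $1/5$.
Therefore
$$\cosh d\big(o,T(c_0,c_k)o\big)=-\la o,Q_{i_1}\cdots Q_{i_k}o\ra\ge\cosh(1/5)^{\lfloor k/6\rfloor}.$$
For $k=1$ the left-hand side is an absolute constant.

Thus the image of a minimal gallery is an $N$-local quasi-geodesic, with constants independent of $N$.
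The hyperbolicity constant of a real hyperbolic space does not depend on its dimension, so the local-to-global principle \cite[Chap.~3]{CDP} applies for $N$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
An element $w\in\widehat W$ permutes the types and the strips.
Let $\theta(w)\in O(V)$ permute the $v_i$ and the $e_S$ accordingly.
It fixes $o$ and conjugates $T(c,c')$ to $T(wc,wc')$.
Hence
$$\alpha(w)=T(c_*,wc_*)\,\theta(w)$$
is a homomorphism, and its orbit map is a quasi-isometric embedding by Lemma \ref{lem:qi}.
Add to $V$ two or three orthonormal vectors fixed by $\alpha$, so that $V=\R^{n,1}$ with $n$ odd.
Choose coordinates in which $o$ is the origin of $\B^n$.

The group $\alpha(\widehat W)$ preserves the $\Z[\varphi]$-module generated by the $v_i$ and the added basis vectors.
The vectors $v_1,v_2,v_4+\varphi(v_1+v_2)$ are orthogonal, with squares $1,1,-\varphi^3$.
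So this module is a lattice in the quadratic space $\la1,\dots,1,-\varphi^3\ra$ over $\Q(\sqrt5)$, whose Galois conjugate is positive definite.
Extend the form to a hermitian form $\mathfrak h$ over $\Q(\zeta_5)$.
Its integral unitary group is a uniform lattice of $U(n,1)$, commensurated by the dense group of rational points.
Let $A$ be a torsion-free subgroup of finite index in this lattice.
Then (1) holds for all sufficiently small $\Delta_1$ of finite index.

Hermitian forms over $\Q(\zeta_5)$ are classified by their rank, discriminant and signatures \cite{Lan}.
So the form of rank three defining $G$ is, after rescaling, an orthogonal summand of $\mathfrak h$.
This gives a holomorphic isometric embedding $\B^2\to\B^n$, equivariant for a homomorphism from a finite index subgroup of $G$ to $A$.
Restricting it to a mirror with label $12$, identified with $\B^1$ by $P_1$, we obtain (3).

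For (2), let $\phi_c$ be the conformal or anticonformal homeomorphism from the chamber $c$ onto $\Pi$ which respects the types of the sides.
It exists because both pentagons are regular, and it is Lipschitz because it widens the corners.
Put $u_0=T(c_*,c)\phi_c$ on $c$.
When $c$ and $c'$ share an edge of type $i$, the maps $\phi_c$ and $\phi_{c'}$ agree on it, and $T(c,c')$ fixes the $i$-th side of $\Pi$ pointwise.
So $u_0$ is well defined, Lipschitz and $\alpha$-equivariant.

As $u_0$ is conformal almost everywhere, $e(u_0)$ is the area of $\Pi$ divided by the area of a chamber.
In curvature $-1$ the first area is $3\pi-\frac{5\pi}2=\frac\pi2$.
In curvature $-4$ the second is $\frac14(3\pi-\pi)=\frac\pi2$.
Thus $e(u_0)=1$.

If $u_0$ minimised the energy among $\Delta_1$-equivariant Lipschitz maps, it would be harmonic, hence smooth.
It is not smooth: $R_SR_{S'}v_i=e_{S'}$, so its two one-sided normal derivatives along an edge are non-zero and orthogonal.
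Some equivariant Lipschitz map $u$ therefore has $e(u)<1$.
\end{proof}

\subsection{Averaging over the commensurator}
We need a soft form of the equidistribution of Hecke points \cite{COU}, and include its short proof.

\begin{lem}\label{lem:hecke}
For every $\eta>0$ there are a finite subset $\Xi$ of the commensurator of $A$ and a probability vector $(\mu_g)_{g\in\Xi}$ with the following property.
If $\phi$ is an $A$-invariant Lipschitz function on the unit tangent bundle of $\B^n$, with mean $\overline\phi$, then
$$\sup_v\Big|\sum_{g\in\Xi}\mu_g\,\phi(gv)-\overline\phi\Big|\le\eta\Lip(\phi).$$
\end{lem}

\begin{proof}
Let $\mathcal S$ be the set of operators $\phi\mapsto\sum\mu_g\,\phi\circ g$, where $\mu$ is a finitely supported, right $A$-invariant probability on the cosets $Ag$ in the commensurator.
It is a convex semigroup acting on $A$-invariant functions.
Its elements preserve means, and do not increase uniform norms, $L^2$-norms or Lipschitz constants.

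For $\phi$ Lipschitz, the uniform closure of $\mathcal S\phi$ is compact and convex.
Its unique element $\phi_0$ of least $L^2$-norm is fixed by $\mathcal S$.
The set where $\phi_0$ is maximal is then invariant under the commensurator, so $\phi_0$ is constant by density.
Hence some element of $\mathcal S$ brings $\phi$ within $\eta/2$ of its mean.

By composing such elements we achieve this for any finite family of functions at once.
Apply this to a finite $\eta/2$-net of the compact set of $1$-Lipschitz functions with mean zero.
\end{proof}

\subsection{The graph of groups}\label{sub:graph}
Let $C_A$ be the constant of \eqref{eq:lip} for $Y=A\backslash\B^n$.
Apply Lemma \ref{lem:hecke} with
\begin{equation}\label{eq:eta}
\eta=\frac{1-\rho}{4C_A}.
\end{equation}
Choose $\Delta_0<\Delta_1$ of finite index such that $g\alpha(\Delta_0)g^{-1}$ and $g\beta(\Delta_0)g^{-1}$ lie in $A$ for all $g\in\Xi$.
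Then choose a torsion-free subgroup $G_0<G$ of finite index with $p_i(G_0)\subset\Delta_0$ for all $i$.

The stabiliser $H_M$ in $G_0$ of a mirror $M$ is a closed surface group.
If $i$ is in the label of $M$, then $p_i$ embeds $H_M$ in $\Delta_0$ with finite index.
Otherwise $p_i(H_M)$ fixes a point of $\B^1$, and so is trivial.

The vertex groups are $A$ and, for each $g\in\Xi$, a copy $G_g$ of $G_0$ and a copy $\Delta_g$ of $\Delta_0$.
Choose one mirror $M$ in each $G_0$-orbit of mirrors with label $12$, $24$, $13$, $25$ or $34$.
For each such $M$ and each $g\in\Xi$ there is an edge with group $H_M$.
It is attached to $G_g$ by inclusion, and to its other end by the monomorphism $j$ below.
The last column gives a $j$-equivariant map $\mathbf j$ from $M$ to $\B^1$ or $\B^n$.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
\text{label}&\text{other end}&j(h)&\mathbf j\\ \hline
12,\ 24&\Delta_g&p_2(h)&P_2\\
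13&A&g\,\alpha(p_1(h))\,g^{-1}&g\circ u\circ P_1\\
25&A&g\,\alpha(p_2(h))\,g^{-1}&g\circ u\circ P_2\\
34&A&g\,\beta(p_3(h))\,g^{-1}&g\circ\iota\circ P_3
\end{array}
\end{equation}
Let $\Ga$ be the fundamental group of this finite connected graph of groups.

\begin{prop}\label{prop:hyp}
The group $\Ga$ is torsion-free, one-ended and hyperbolic, and $A$ is quasi-convex in it.
\end{prop}

\begin{proof}
We use the combination theorem \cite{BF} \cite{Kap}: if a finite graph of hyperbolic groups has quasi-isometrically embedded edge groups, and all long enough segments of its Bass--Serre tree have trivial stabiliser, then its fundamental group is hyperbolic and its vertex groups are quasi-convex.

The edge groups are quasi-isometrically embedded by Proposition \ref{prop:surface}.
The edges of the tree at a vertex of type $G_g$ correspond to distinct mirrors.
A non-trivial element of $G_0$ preserving two mirrors would have its axis in both, but distinct complex geodesics share at most one point.
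Every segment of length three has an interior vertex of type $G_g$, so it has trivial stabiliser.

The vertex groups are torsion-free, and hence so is $\Ga$.
They are one-ended and the edge groups are infinite, so $\Ga$ is freely indecomposable, and it is one-ended by Stallings' theorem.
\end{proof}

\section{Growth of cocycles}\label{sec:growth}

This section contains the proof of Theorem \ref{thm:walk}.
Let $\Ga$ act affinely on a Hilbert space, with cocycle $b(\gamma)=\gamma\cdot0$.
Each vertex group $\Ga_v$ acts freely and cocompactly on a ball.
Fix on this ball a smooth compactly supported function $\chi_v$ whose $\Ga_v$-translates sum to $1$, and define the equivariant map
$$f_v^0(x)=\sum_{\gamma\in\Ga_v}\chi_v(\gamma^{-1}x)\,b(\gamma).$$
We rescale the Hilbert space so that $\|b\|\le1$ on a fixed finite generating set of $\Ga$, and $\|df_v^0\|_{C^3}\le1$ for all $v$.
With this normalisation, all the constants in this section are independent of the action.

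For $0<\lambda\le1$ let $f_v=f_v^0+w_v$ be given by Lemma \ref{lem:resolvent}, and put
$$r^2=1+\sum_v\|w_v\|_2^2,\qquad \e=\lambda r^2.$$

\begin{prop}\label{prop:key}
One has $\sum_v e(f_v)\prec\e$, uniformly in $\lambda$.
\end{prop}

The proof begins with a comparison of the two ends of an edge.

\begin{lem}\label{lem:edge}
Consider the edge associated with $g$ and $M$, and let $v$ be its end other than $G_g$.
Then
$$e(f_{G_g}|_M)\le e(f_v\circ\mathbf j)+O(\e).$$
If the label of $M$ is $12$, $24$ or $34$, the two energies differ by $O(\e)$.
\end{lem}

\begin{proof}
There is $t\in\Ga$ with $tj(h)t^{-1}=h$ for all $h\in H_M<G_g$.
The maps $f=f_{G_g}|_M$ and $f'=t\circ f_v\circ\mathbf j$ are then equivariant for the same action of $H_M$.
On a fixed compact fundamental domain both have norm $O(r)$, by Lemma \ref{lem:resolvent}.
Hence $\|f-f'\|_\infty\prec r$.

Since $M$ is a complex curve, $\|\square f\|_\infty\prec\|dd^cf_{G_g}\|_\infty\prec\lambda r$.
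So \eqref{eq:expand} gives
$$e(f')\ge e(f)+2(\square f,f'-f)\ge e(f)-O(\e).$$
For the labels $12$, $24$ and $34$, the map $\mathbf j$ is an isometry onto a complex geodesic, and the roles of $f$ and $f'$ can be exchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $g\in\Xi$ and write
$$e_{ij}=e_{ij}(f_{G_g}),\qquad a_g=e(f_A\circ g\circ u),\qquad a'_g=e(f_A\circ g\circ\iota).$$
Average Lemma \ref{lem:edge} over the components of each $C_{ij}$.
Up to errors $O(\e)$,
\begin{equation}\label{eq:edges}
e_{12}=e(f_{\Delta_g})=e_{24},\qquad e_{34}=a'_g,\qquad e_{13}\le a_g,\qquad e_{25}\le a_g.
\end{equation}
By Lemma \ref{lem:resolvent}, $\|df_{G_g}\|_\infty\|dd^cf_{G_g}\|_\infty\prec\e$.
So Lemma \ref{lem:balance} gives $e_{12}+e_{34}=e_{13}+e_{24}+O(\e)$, and therefore
\begin{equation}\label{eq:wrong}
a'_g\le a_g+O(\e).
\end{equation}

Now apply Lemma \ref{lem:hecke} to $\phi(v)=\|df_A(v)\|^2$.
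Its mean is $e(f_A)$, and its Lipschitz constant $\ell$ is at most $C_A(e(f_A)+\e)$.
Integrating over the two surfaces, we get
$$\sum_g\mu_ga'_g\ge e(f_A)-\eta\ell,\qquad \sum_g\mu_ga_g\le\rho\,\big(e(f_A)+\eta\ell\big).$$
Together with \eqref{eq:wrong} and \eqref{eq:eta}, this yields
$$(1-\rho)\,e(f_A)\le2\eta\ell+O(\e)\le\frac{1-\rho}2\,e(f_A)+O(\e).$$
Thus $e(f_A)\prec\e$, and Lemma \ref{lem:resolvent} gives
\begin{equation}\label{eq:sup}
\|df_A\|_\infty^2\prec\e.
\end{equation}

It follows from \eqref{eq:edges} that $e_{13}$, $e_{25}$ and $e_{34}$ are $O(\e)$.
Up to $O(\e)$ we have
\begin{gather*}
e_{13}+e_{25}=e_{12}+e_{35}=e_{15}+e_{23},\\
e_{34}+e_{25}=e_{23}+e_{45}=e_{24}+e_{35},\qquad e_{12}+e_{34}=e_{14}+e_{23}.
\end{gather*}
Since the $e_{ij}$ are non-negative, all ten of them are $O(\e)$.
Hence $e(f_{G_g})\prec\e$ by Lemma \ref{lem:balance}, and $e(f_{\Delta_g})\prec\e$ by \eqref{eq:edges}.
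\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walk}]
Let $\Psi(\lambda)=\lambda r^2+\sum_ve(f_v)$.
By \eqref{eq:expand},
$$\Psi(\lambda)=\lambda+\sum_v\Big(e(f_v^0)-\big((\square+\lambda)^{-1}\square f_v^0,\square f_v^0\big)\Big).$$
So $\Psi(1)\prec1$ and $\Psi'(\lambda)=r^2$.
By Proposition \ref{prop:key} there is $\kappa\in(0,1)$, independent of the action, with $\kappa\Psi\le\lambda\Psi'$ on $(0,1]$.
Then $\lambda^{-\kappa}\Psi(\lambda)$ is non-decreasing, and
$$\lambda r^2\le\Psi(\lambda)\prec\lambda^\kappa.$$

Take $\lambda=1/k$ and $x=f_A(0)$.
We have $\|x\|\prec r$, and $\E\|Z_1x-x\|^2\prec\lambda r^2$ by \eqref{eq:sup}.
For any affine action on a Hilbert space, a simple random walk satisfies $\E\|Z_kx-x\|^2\prec k\,\E\|Z_1x-x\|^2$ with an absolute constant \cite[Theorem 2.1]{NP}.
Since $\|b(\gamma)\|\le\|\gamma x-x\|+2\|x\|$, we obtain
$$\E\|b(Z_k)\|^2\prec k\lambda r^2+r^2\prec k^{1-\kappa}.\qedhere$$
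\end{proof}

\section{A-T-menability}\label{sec:haag}

\subsection{The affine action of the bent surface}
Consider the two conditionally negative functions on $\Delta$ given by
$$\sigma(h)=\|\Phi(h0)\|^2,\qquad \tau(h)=\|\Phi(\alpha(h)0)\|^2+\|\mathbf 1_h-\mathbf 1_1\|_{\ell^2(\Delta)}^2.$$
The first comes from $\B^1$ and the second from $\B^n$.
For $x\in\B^n$ let
$$D(x)^2=\inf_m\Big(\big\|\Phi(x)-\sum_hm_h\Phi(\alpha(h)0)\big\|^2+\sum_hm_h^2\Big),$$
where $m$ runs over the finitely supported real functions on $\Delta$ with sum $1$.

\begin{prop}\label{prop:dom}\
\begin{enumerate}
\item There is $C_0>0$ such that $\psi=C_0\tau-2\sigma$ is conditionally negative.
\item $D(x)\to\infty$ as $d(x,\alpha(\Delta)0)\to\infty$.
\end{enumerate}
\end{prop}

We use the classical description of the special representation of $SO(n,1)$ by a critical Sobolev space.
Let $\Sigma=\partial\HH^n$, a sphere of even dimension $q=n-1$.
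Let $\nu_x$ be the visual probability measure seen from $x\in\HH^n$.
For a function $F$ on $\Sigma$ put
$$\widehat F(x)=\int F\,d\nu_x,\qquad \|F\|_*^2=\sum_{l=1}^{q/2}\|\nabla^lF\|_{L^2}^2.$$

\begin{lem}\label{lem:sob}
For $F\in W^{q/2,2}(\Sigma)$ and every finitely supported real function $m$ on $\HH^n$ with sum $0$,
$$\Big|\sum_xm_x\widehat F(x)\Big|\prec\|F\|_*\,\Big\|\sum_xm_x\Phi(x)\Big\|.$$
\end{lem}

\begin{proof}
Let $\mu=\sum m_x\nu_x$ and $\Phi(\mu)=\bigoplus_kk^{-1/2}\int\xi^{\otimes k}d\mu(\xi)$.
Then
$$\|\Phi(\mu)\|^2=-\iint\log(1-\la\xi,\xi'\ra)\,d\mu(\xi)\,d\mu(\xi').$$
By the Funk--Hecke formula, this kernel acts on spherical harmonics of degree $l\ge1$ by a positive constant times $(l-1)!/(l+q-1)!\asymp l^{-q}$ (see \cite{Bec}).
As $\mu$ has mass zero, $|\int F\,d\mu|\prec\|F\|_*\|\Phi(\mu)\|$.

Next consider
$$U(x)=\la\Phi(x),\Phi(\mu)\ra=-\int\log\frac{1-\la x,\xi\ra}{\sqrt{1-|x|^2}}\,d\mu(\xi).$$
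The integrand is a Busemann function of $\HH^n$, so its Laplacian is a constant independent of $\xi$.
Thus $U$ is harmonic on $\HH^n$.
The formula $U(x)=-\int\log(1-\la x,\xi\ra)\,d\mu(\xi)$ shows that it is continuous up to $\Sigma$, so $U(x)=\int U\,d\nu_x$.
It follows that
$$\Big\la\sum_xm_x\Phi(x),\Phi(\mu)\Big\ra=\int U\,d\mu=\|\Phi(\mu)\|^2,$$
and hence $\|\Phi(\mu)\|\le\|\sum m_x\Phi(x)\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dom}]
Let $\Omega\subset\Sigma$ be the domain of discontinuity of $\alpha(\Delta)$.
By convex cocompactness, $\Delta$ acts properly and cocompactly on $\HH^n\cup\Omega$.
Choose a smooth function $\chi\ge0$ with compact support $K\subset\Omega$, such that the functions $\chi_h=\chi\circ\alpha(h)^{-1}$ sum to $1$ on $\Omega$.
Put $r_h=e^{-d(0,\alpha(h)0)}$.
Then
\begin{equation}\label{eq:whitney}
\|\nabla^l\chi_h\|_\infty\prec r_h^{-l}\quad(l\le q/2),\qquad \nu_0(\alpha(h)K)\prec r_h^q,\qquad \sum_h(1+|h|)^2r_h^q<\infty.
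\end{equation}
The first bound holds because $\|\operatorname{Ad}\alpha(h)^{\pm1}\|\asymp r_h^{-1}$.
The second follows from the formula for the Poisson kernel, since the orbit of $0$ stays at positive Euclidean distance from $K$.
The third holds because the orbit is quasi-isometrically embedded in $\HH^{q-1}$, whose volume growth exponent is $q-2$.

\smallskip
\emph{Proof of (1).}
For $a:\Delta\to\R$ write $\|\nabla a\|^2=\sum_{h,s}|a(hs)-a(h)|^2$, where $s$ runs over a finite symmetric generating set.
Suppose that this is finite, and let $F=\sum_ha(h)\chi_h$.

On $\alpha(h)K$ we have $F-a(h)=\sum_s(a(hs)-a(h))\chi_{hs}$, where $s$ now runs over a fixed finite subset of $\Delta$.
By \eqref{eq:whitney}, for $1\le l\le q/2$,
$$\int_\Omega|\nabla^lF|^2\prec\sum_{h,s}r_h^{q-2l}\,|a(hs)-a(h)|^2\prec\|\nabla a\|^2.$$
Also $F\in L^2$, because $a$ grows at most linearly.
The complement of $\Omega$ lies in a sphere of codimension two, which is removable for Sobolev functions.
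So $F\in W^{q/2,2}(\Sigma)$ and $\|F\|_*\prec\|\nabla a\|$.

Moreover $\widehat F(\alpha(h)0)=\sum_{s\in\Delta}c_s\,a(hs)$, where the numbers $c_s=\int\chi_s\,d\nu_0\prec r_s^q$ have sum $1$.
Hence
$$\big\|\widehat F(\alpha(\cdot)0)-a\big\|_{\ell^2}\le\sum_sc_s|s|\,\|\nabla a\|\prec\|\nabla a\|.$$
With Lemma \ref{lem:sob} we get, for every finitely supported $m$ on $\Delta$ with sum $0$,
\begin{equation}\label{eq:dual}
\Big|\sum_hm_ha(h)\Big|\prec\|\nabla a\|\,\Big(\big\|\sum_hm_h\Phi(\alpha(h)0)\big\|+\|m\|_{\ell^2}\Big).
\end{equation}

For a unit vector $y\in\cH_1$, the function $z\mapsto\la\Phi(z),y\ra=\operatorname{Re}\sum_k\overline{y_k}z^k/\sqrt k$ is harmonic on $\B^1$, with Dirichlet integral $\pi$.
By the interior gradient estimate on the $\Delta$-translates of a large disc, the function $a(h)=\la\Phi(h0),y\ra$ satisfies $\|\nabla a\|\prec1$.
Taking the supremum over $y$ in \eqref{eq:dual} gives
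$$\Big\|\sum_hm_h\Phi(h0)\Big\|^2\prec\Big\|\sum_hm_h\Phi(\alpha(h)0)\Big\|^2+\|m\|_{\ell^2}^2.$$
The two sides are $-\frac12\sum m_hm_{h'}\sigma(h^{-1}h')$ and $-\frac12\sum m_hm_{h'}\tau(h^{-1}h')$.
This is (1).

\smallskip
\emph{Proof of (2).}
Suppose that $D(x_k)$ is bounded while $d(x_k,\alpha(\Delta)0)\to\infty$.
The function $D$ is $\alpha(\Delta)$-invariant and satisfies $|D(x)-D(x')|\le\|\Phi(x)-\Phi(x')\|$.
The vectors $\Phi(\alpha(h)0)$ are real, so $D(x)\ge\frac12\|\Phi(x)-\Phi(\overline x)\|$.
Thus $x_k$ stays at bounded distance from the midpoint of $[x_k,\overline{x_k}]$, which lies in $\HH^n$.
We may therefore assume that $x_k\in\HH^n$ and, by cocompactness, that $x_k\to\xi\in\Omega$.

In a chart centred at $\xi$, take a smooth function $0\le F_0\le1$ equal to $1$ on the ball of radius $1$ and supported in the ball of radius $2$.
Let
$$F_J(y)=\frac1J\sum_{J\le i<2J}F_0(2^iy).$$
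The derivatives of the summands live on disjoint annuli, and their $L^2$-norms are bounded up to order $q/2$.
Hence $\|F_J\|_*\to0$ as $J\to\infty$.
The measure $\sum_h\nu_{\alpha(h)0}$ has density $O(\sum_h r_h^q)$ near $\xi$, so $\sum_h\widehat{F_J}(\alpha(h)0)\to0$ as well.

Lemma \ref{lem:sob} and the definition of $D$ give
$$\widehat{F_J}(x_k)\prec D(x_k)\Big(\|F_J\|_*+\sum_h\widehat{F_J}(\alpha(h)0)\Big).$$
For fixed $J$ the left-hand side tends to $1$ as $k\to\infty$, because $F_J=1$ near $\xi$.
This is a contradiction when $J$ is large.
\end{proof}

\subsection{Matching the vertex actions}

\begin{prop}\label{prop:haag}
The group $\Ga$ is a-T-menable.
\end{prop}

\begin{proof}
We check the hypotheses of Proposition \ref{prop:glue}.
Let $\Delta$ act affinely on a Hilbert space $\cH_\psi$ so that the origin has the displacement function $\psi$ of Proposition \ref{prop:dom}.
The vertex groups act properly on the spaces
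\begin{align*}
X_A&=\cH_n\oplus\ell^2(A),\qquad\qquad X_{\Delta_g}=\cH_\psi\oplus\cH_1,\\
X_{G_g}&=\cH_2\oplus p_1^*\cH_\psi\oplus p_1^*\cH_1\oplus p_2^*\cH_\psi\oplus p_5^*\cH_1,
\end{align*}
where $p_i^*$ means that the action is through $p_i$.

Consider the edge associated with $g$ and $M$, and let $p_i$ be the forgetful homomorphism used for it in \eqref{eq:table}.
Let $x\in M$ be the point with $P_i(x)=0$.
At the end $G_g$ we mark the point
$$\big(\Phi(x),\ y,\ \Phi(P_1x),\ 0,\ \Phi(P_5x)\big),$$
where $y=\delta_M\cdot0$ if the label is $12$, and $y=0$ otherwise.
At the other end we mark $(0,0)$ for the labels $12$ and $24$, the point $(\Phi(g0),\mathbf 1_1)$ for $13$ and $25$, and the point $(\Phi(g\iota(0)),0)$ for $34$.

By the properties of the maps $P_k$ listed in Subsection \ref{sub:DM}, the displacement of $h\in H_M$ at these points is the value at $p_i(h)$ of the following functions.
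The five middle columns correspond to the five summands of $X_{G_g}$.
$$
\begin{array}{c|ccccc|c|c}
\text{label}&\cH_2&p_1^*\cH_\psi&p_1^*\cH_1&p_2^*\cH_\psi&p_5^*\cH_1&\text{total}&\text{other end}\\ \hline
12&\sigma&\psi&\sigma&\psi&0&2(\psi+\sigma)&\psi+\sigma\\
24&\sigma&0&0&\psi&0&\psi+\sigma&\psi+\sigma\\
13&\sigma&\psi&\sigma&0&0&C_0\tau&\tau\\
25&\sigma&0&0&\psi&\sigma&C_0\tau&\tau\\
34&\sigma&0&0&0&0&\sigma&\sigma
\end{array}
$$
In the first row we used $p_1=\delta_Mp_2\delta_M^{-1}$ on $H_M$.
The last two columns are proportional in every row, which is hypothesis (a).

Hypothesis (b) is empty at $\Delta_g$, where the edge groups have finite index.
At $G_g$, and at $A$ for the label $34$, the edge group acts cocompactly on a complex geodesic.
Only finitely many of its cosets bring this geodesic within a given distance of $0$.
So (b) follows from \eqref{eq:hull}, applied in the first summand.

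Finally, consider an edge at $A$ with label $13$ or $25$.
The translate of its affine hull by $\gamma\in A$ is at distance at least $D(g^{-1}\gamma^{-1}0)$ from the origin.
If this is bounded, Proposition \ref{prop:dom}(2) shows that $\gamma^{-1}0$ is within bounded distance of $g\alpha(\Delta)0$, hence of $j(H_M)0$.
This leaves finitely many cosets $\gamma j(H_M)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Propositions \ref{prop:hyp} and \ref{prop:haag}, it remains to bound the exponent.
Since $A$ is non-amenable, $\sup_\gamma\mathbb P(Z_k=\gamma)$ decays exponentially by Kesten's theorem.
Balls in $\Ga$ grow at most exponentially.
So there is $c>0$ such that $|Z_k|\ge ck$ with probability tending to $1$.
If $|\gamma|^a\prec1+\|b(\gamma)\|$, Theorem \ref{thm:walk} then gives $k^{2a}\prec k^{1-\kappa}$.
Hence $\comp(\Ga)\le\frac{1-\kappa}2$.
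\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cons}]
By Theorem \ref{thm:main}, no cocycle satisfies $|\gamma|\prec1+\|b(\gamma)\|^2$.
With the \v{S}varc--Milnor lemma, this gives (1).
It also gives (3), because the distances of the spaces listed there are conditionally negative kernels \cite{CDH} \cite{FH}.

For (2), the theorem of \cite{Bou} quoted in the introduction provides $\phi\in L^2_0$ with $(I'\phi,\phi)<0$.
The expansion of the kernel of $I_s$, carried out in \cite[Section 3]{Bou}, gives
$$(I_s\phi,\phi)=2(1-s)\delta\,(I'\phi,\phi)+O\big((1-s)^2\big).$$
This is negative for all $s<1$ close enough to $1$.
\end{proof}

\appendix
\section{Gluing affine actions up to scale}\label{app}

Let $\Ga$ be the fundamental group of a finite graph of countable groups.
Suppose that each vertex group $\Ga_v$ has a proper affine action on a Hilbert space $X_v$.
For each edge $e$ and each end $v$ of $e$, suppose that a point $x_{e,v}\in X_v$ is marked.
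Let $X_{e,v}$ be the closed affine hull of its $\Ga_e$-orbit.

\begin{prop}\label{prop:glue}
Assume that for every edge $e$:
\begin{enumerate}
\item[(a)] the displacement functions on $\Ga_e$ of the two marked points are positive multiples of each other;
\item[(b)] for each end $v$ and each $R$, only finitely many cosets $\gamma\Ga_e\subset\Ga_v$ satisfy $d(0,\gamma X_{e,v})\le R$.
\end{enumerate}
Then $\Ga$ is a-T-menable.
\end{prop}

\begin{proof}
By (a), the two affine hulls attached to an edge are related by a $\Ga_e$-equivariant similarity.
Pass to the Bass--Serre tree $\mathcal T$.
We obtain a $\Ga$-equivariant family of affine Hilbert spaces indexed by its vertices, still denoted $X_v$, and for each edge a similarity between closed affine subspaces of the two adjacent spaces.

Since $\mathcal T$ is a tree, we can rescale the $X_v$ so that all these similarities become isometries.
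The rescaling is unique up to one global factor.
Each $\gamma\in\Ga$ therefore multiplies all the new distances by the same number $\vartheta(\gamma)$, and $\vartheta:\Ga\to\R_{>0}$ is a homomorphism.
Write $X_e$ for the subspace shared by the two ends of an edge $e$.

We amalgamate the spaces orthogonally, in the standard way.
Fix a root $v_0$.
For $v\ne v_0$ write $X_v=X_e\oplus N_v$, where $e$ is the edge at $v$ pointing to the root.
All the vertex spaces then embed, inductively, in
$$X=X_{v_0}\oplus\bigoplus_{v\ne v_0}N_v.$$
For every edge $e$, the affine spans of the vertex spaces on its two sides are orthogonal modulo $X_e$.

Let $e_1,\dots,e_k$ be the path from a vertex $v$ to a vertex $v'$.
Given $x_0\in X_v$, let $x_i$ be the orthogonal projection of $x_{i-1}$ onto $X_{e_i}$.
The orthogonality above gives, for $y\in X_{v'}$,
\begin{equation}\label{eq:markov}
\|x_0-y\|^2=\sum_{i=1}^k\|x_{i-1}-x_i\|^2+\|x_k-y\|^2.
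\end{equation}
This formula does not involve the root.
So $\Ga$ acts on $X$ by similarities of ratio $\vartheta$, and $\Ga_0=\ker\vartheta$ acts by isometries.

Fix $x_0\in X_{v_0}$ and $R>0$.
Consider the elements $\gamma\in\Ga_0$ with $\|\gamma x_0-x_0\|\le R$ and $d_{\mathcal T}(v_0,\gamma v_0)\le R$.
By \eqref{eq:markov}, the path from $v_0$ to $\gamma v_0$ satisfies $d(x_{i-1},X_{e_i})\le R$ for all $i$.
By (b), there are finitely many choices for each successive edge.
So these elements lie in finitely many cosets of $\Ga_{v_0}$.
As $\Ga_{v_0}$ acts properly on $X_{v_0}$, there are finitely many of them.

Thus $\gamma\mapsto\|\gamma x_0-x_0\|^2+d_{\mathcal T}(v_0,\gamma v_0)$ is a proper conditionally negative function on $\Ga_0$.
The quotient $\Ga/\Ga_0$ is abelian, and a countable group having an a-T-menable normal subgroup with amenable quotient is a-T-menable \cite[Section 6.1]{CCJJV}.
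\end{proof}

\end{document}
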